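# Colmez's conjecture for rational characters, and the size of the Faltings height of every CM abelian variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhao reduced Colmez's conjecture on Faltings heights to one identity for each pair of embeddings of a CM field. We prove Colmez's conjecture for all rational-valued odd Artin characters. This establishes Zhao's identities for many pairs and many Galois groups. We also prove unconditionally that the Faltings height of every CM abelian variety of a given dimension has the order of magnitude of the logarithm of its discriminant. In particular, only finitely many such varieties have bounded height. This finiteness was previously known assuming both the Colmez and Artin conjectures.

## 1. Introduction

### 1.1 The conjecture and Zhao's reduction

Let $h$ be the stable Faltings height, normalized as in [YZ]. Let $E$ be a CM field of degree $2g$, with maximal real subfield $F$ and absolute discriminant $d_E$. Let $\tilde E\subset\mathbb C$ be its Galois closure, $G=\operatorname{Gal}(\tilde E/\mathbb Q)$, and $\iota\in G$ complex conjugation.

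A function $f$ on $G$ is *odd* if $f(\iota x)=-f(x)$. Write $f^0$ for its average under conjugation. We use three linear functionals on odd class functions. The first is Colmez's period height $ht$, with the sign convention of [Zh]. The others are given on characters by
$$Z(\chi)=L'(0,\bar\chi)/L(0,\bar\chi),\qquad \mu(\chi)=\log(\text{conductor of }\chi).$$
Extend all three to odd functions through $f\mapsto f^0$, and put $\mathcal E=ht+Z$. **Colmez's conjecture** [Co93] is that $\mathcal E=0$.

For embeddings $\sigma,\tau$ of $E$ and a CM type $\Phi$, put
$$b_{\sigma,\tau}(x)=\tfrac12(1_{x\sigma=\tau}-1_{x\sigma=\bar\tau}),\qquad b_\Phi=\sum_{\sigma,\tau\in\Phi}b_{\sigma,\tau},\qquad b_\Phi^0=\sum_\chi m_\chi(\Phi)\chi .$$
Colmez proved that an abelian variety of type $(\mathcal O_E,\Phi)$ has height $h(\Phi)=(ht-\frac12\mu)(b_\Phi)$. The conjectured value is therefore
$$h^{\rm Col}(\Phi)=-(Z+\tfrac12\mu)(b_\Phi).$$
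Zhao's main theorem [Zh, Theorem 1.5, in the form of Corollary 2.6] reduces $h(\Phi)=h^{\rm Col}(\Phi)$ to the *pair identities*
$$\mathcal E(b_{\sigma,\tau}+b_{\tau,\sigma})=0. \tag{1}$$

### 1.2 The best previous results

**Exact formulas.** Colmez [Co93] and Obus [Ob] proved $\mathcal E(\chi)=0$ for odd Dirichlet characters. Andreatta–Goren–Howard–Madapusi Pera [AGHM] and Yuan–Zhang [YZ] proved the averaged formula
$$\bar h(E):=2^{-g}\sum_\Phi h(\Phi)=-\frac12\frac{L'(0,\chi_{E/F})}{L(0,\chi_{E/F})}-\frac14\log\frac{d_E}{d_F}. \tag{2}$$
Equivalently, $\mathcal E(b_{\tau,\tau})=0$. Known non-abelian cases include quartic fields and Weyl CM fields [Ya, BM], and certain unitary CM types [YY, Pa].

**Lower bounds.** To my knowledge, the best unconditional lower bound valid for all CM abelian varieties of dimension $g$ was a constant. Colmez [Co98] obtained a logarithmic lower bound for maximal orders, assuming his conjecture and Artin's. Under the same two conjectures, Mocz [Mo] proved that there are finitely many CM abelian varieties of given dimension and bounded height. She proved this unconditionally within an isogeny class.

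**Upper bounds.** Tsimerman [Ts] deduced $h(\Phi)\le d_E^{o(1)}$ from (2). The recent exclusion of Landau–Siegel zeros [OAI, Ke] improves this to $O_g(\log d_E)$.

### 1.3 New results

**Theorem A.**

1. $\mathcal E(f)=0$ for every odd class function $f$ such that $f(x^a)=f(x)$ for all $a$ prime to $|G|$. In particular, Colmez's conjecture holds for every rational-valued odd character.
2. Let $E$ be Galois and $\tau=x\sigma$. Then (1) holds if every generator of $\langle x\rangle$ is conjugate to $x$ or $x^{-1}$. In particular it holds, for any $G$, when $x$ has order $2,3,4$ or $6$.
3. We have $h(\Phi)=h^{\rm Col}(\Phi)$ if $m_\chi(\Phi)\in\mathbb Q$ for every irreducible $\chi$ of degree greater than $1$. This is automatic for those $\chi$ for which $\chi+\bar\chi$ is rational-valued.
4. We have $h(\Phi)=h^{\rm Col}(\Phi)$ for all CM types of all CM fields of degree at most $10$, except possibly when $G$ is dihedral of order $16$ or $20$.

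Part 3 covers all CM types of all CM subfields of $\tilde E$ when $G$ is a product of Weyl groups, such as $S_n\times C_2$, or has exponent dividing $4$ or $6$. Part 1 is the analogue of Tate's theorem on Stark's conjecture for rational characters.

For a CM abelian variety $A$, let $D_A$ be the absolute discriminant of the centre of $\operatorname{End}(A)$. The next theorem makes no assumption on the Galois group, the order, simplicity or polarization.

**Theorem B.** There are $c_g,C_g>0$ such that every CM abelian variety $A/\overline{\mathbb Q}$ of dimension $g$ satisfies
$$c_g\log D_A-C_g\ \le\ h(A)\ \le\ C_g\log D_A .$$
In particular, there are only finitely many isomorphism classes of CM abelian varieties of dimension $g$ and bounded Faltings height.

The lower bound is the main new result. The upper bound also follows from [OAI]. We give an independent proof from the following new inequality between the heights of pairs. Put
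$$w(\tau,\sigma)=(ht-\mu)(b_{\tau,\sigma}),\qquad a_E=w(\tau,\tau)+\frac{\log d_E}{4g}=\frac1g\Big(\bar h(E)+\frac14\log d_F\Big).$$

**Theorem C.** For every $\epsilon>0$, every CM type $\Phi$ and every $\tau\in\Phi$,
$$\sum_{\sigma\in\Phi\setminus\{\tau\}}|w(\tau,\sigma)|\le(1+\epsilon)a_E+C_{g,\epsilon},\qquad h(\Phi)\le(2+\epsilon)\,g\,a_E+C_{g,\epsilon}.$$

**Corollary D.** Fix $\eta>0$. Suppose that $\Phi$ is primitive and $\zeta_{\tilde E}$ has no zero with $\operatorname{Re}s>1-\eta$. If $d_E$ is large in terms of $g$ and $\eta$, then $h(\Phi)/h^{\rm Col}(\Phi)$ lies between two positive constants depending only on $g$.

Such zero-free half-planes have recently been announced [QRH]. Theorems A–C do not use them. We do not prove the exact conjecture for general irrational characters.

Below, $C$ denotes varying positive constants depending only on $g$, and on $\epsilon$ when it is present.

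## 2. Proof of Theorem A

**Part 1.** For a subset $H\subset G$, put $e_H=1_H-1_{\iota H}$. If $H$ is a subgroup not containing $\iota$, then $\tilde E^H$ is a CM field, and $e_H=2b_{\tau,\tau}$ for its inclusion $\tau$ in $\mathbb C$. So (2) gives $\mathcal E(e_H)=0$.

For cyclic $H$, let $H^*$ be its set of generators. We claim that $\mathcal E(e_{H^*})=0$. There are three cases.

- If $\iota\notin H$, the claim follows by induction from $e_H=\sum_{H'\le H}e_{H'^*}$.
- If $\iota\in H$ and $4$ divides $|H|$, then $\iota H^*=H^*$, so $e_{H^*}=0$.
- Otherwise $H=H'\times\langle\iota\rangle$ with $|H'|$ odd, and $e_{H^*}=-e_{H'^*}$.

The function $f$ is constant on each $H^*$ and is odd. Hence $f=\frac12\sum_H f(H^*)e_{H^*}$, and $\mathcal E(f)=0$.

**Part 2.** Here $2(b_{\sigma,\tau}+b_{\tau,\sigma})=e_{\{x\}}+e_{\{x^{-1}\}}$. The set $\langle x\rangle^*$ is stable under inversion. By hypothesis, the class average of this function is therefore a multiple of $e_{\langle x\rangle^*}^0$.

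**Part 3.** The function $b_\Phi$ is rational-valued and invariant under inversion, so
$$m_\chi=\frac1{2|G|}\sum_x b_\Phi(x)(\chi+\bar\chi)(x).$$
This proves the last assertion of Part 3. It also shows that $m_{\chi^\gamma}=m_\chi^\gamma$ for $\gamma\in\operatorname{Aut}(\mathbb C)$. Under the hypothesis, the non-linear part of $b_\Phi^0$ is thus a combination of rational-valued odd characters, and Part 1 applies. The linear part is covered by Colmez and Obus.

**Part 4.** Let $V$ be the space of odd functions on $\operatorname{Hom}(E,\mathbb C)$. It is a faithful $g$-dimensional representation of $G$ by signed permutations. With $\varphi=1_\Phi-1_{\bar\Phi}$ we have
$$b_\Phi(x)=\tfrac14\langle x\varphi,\varphi\rangle. \tag{3}$$
So only constituents of $V$ have $m_\chi\neq0$.

Suppose $g\le5$ and Part 3 does not apply. Then $V$ has a non-linear constituent $\chi$ with $\chi+\bar\chi$ irrational. All Galois conjugates of $\chi$ occur in $V$. Hence $\chi$ has degree $2$, occurs once, and has a real quadratic field of values.

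A real-valued irreducible character occurring once in a real representation is realizable over $\mathbb R$. The image of this representation contains $-1$, so it is dihedral of order $2n$ with $n\in\{8,10,12\}$. The conjugate character $\chi'$ has the same kernel.

If $g=4$, then $G$ is this dihedral group. No signed permutation of four letters has order $10$ or $12$, so $|G|=16$.

If $g=5$, then $V=\chi+\chi'+\varepsilon$ with $\varepsilon$ quadratic. Since $5$ divides $|G|$, we have $n=10$. An $\varepsilon$-eigenvector can be scaled to have entries $\pm1$. Hence $G=\langle\iota\rangle\times\ker\varepsilon$, with $\ker\varepsilon\subset S_5$. The group $\ker\varepsilon$ is non-abelian, embeds in the dihedral group of order $20$, and has no element of order $10$. It is therefore dihedral of order $10$, and $G$ is dihedral of order $20$. ∎

## 3. The lower bound in Theorem B

We divide $A\times A$ by the graph of an endomorphism $u$ of $A[p]$. If $u$ comes from an endomorphism of $A$, the height does not change. We show that if $u$ has distinct eigenvalues, then along any curve in moduli the height increases on average by at least $\frac12\log p$. A large Galois orbit of CM points of small height would produce a curve contradicting this.

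The use of $p$-adic Hodge theory to control heights under isogeny follows Mocz [Mo] and Kisin–Mocz [KM]. Comparing small points with the large height of a modular correspondence is in the spirit of Habegger [Ha].

### 3.1 Results used

For a semiabelian scheme, $\Omega$ denotes the bundle of invariant differentials, and $\omega=\det\Omega$. The Weil height is $h_W$.

**(F1)** [FC, Chapter V] The minimal compactification of $\mathcal A_n$ over $\mathbb Z$ is embedded in projective space by modular forms $x_i$ of some weight $m$. These forms generate $\omega^m$ for any generically principally polarized semiabelian scheme over a normal noetherian base. Moreover,
$$|h_W(x(A))-m\,h(A)|\le C\log(2+h_W(x(A))).$$
In particular, $h\ge -C$.

**(F2)** [MB, IX.2.1] For a generically abelian semiabelian scheme over a normal excellent base, some power of $\omega$ is globally generated.

**(F3)** [Ra] We have $h(A^t)=h(A)$. For an isogeny $\phi:A\to B$ of semistable abelian varieties over a number field $K$, Faltings' formula reads
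$$h(B)-h(A)=\tfrac12\log\deg\phi-[K:\mathbb Q]^{-1}\log\#(\omega_A/\phi^*\omega_B).$$

**(F4)** [Fa, Théorèmes 2, 3] Let $p$ be odd and $\mathcal O=\mathcal O_{\mathbb C_p}$. Let $\mathcal G/\mathcal O$ be a finite flat commutative group scheme of $p$-power order. The cokernel of the Hodge–Tate map
$$\operatorname{Hom}(\mathcal G,\mathbb G_m)\otimes\mathcal O\to\Omega_{\mathcal G},\qquad\lambda\mapsto\lambda^*(dT/T),$$
is killed by $p^{1/(p-1)}$.

**(F5)** [Ts, §5] There is $b=b_g>0$ such that the moduli point of a principally polarized CM abelian variety $A$ has degree $\gg_g D_A^{\,b}$ over $\mathbb Q$.

### 3.2 The auxiliary family

Fix a prime $p>8g$ and a matrix $u\in M_{2g}(\mathbb F_p)$ with $2g$ distinct eigenvalues in $\overline{\mathbb F}_p$. Let $S/\overline{\mathbb Q}$ be the irreducible fine moduli space of principally polarized abelian $g$-folds with a symplectic basis of the $p$-torsion. Let $A$ be the universal family, and define
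$$\phi:A\times A\longrightarrow B=(A\times A)/\{(a,ua):a\in A[p]\}.$$
This isogeny has degree $p^{2g}$.

Zarhin's trick [MB, IX.1.1] gives a principal polarization on $(B\times B^t)^4$ over $S$. By (F1), with a common weight $m$, the families $A$ and $(B\times B^t)^4$ define morphisms
$$x:S\to\mathbb P^r,\qquad y:S\to\mathbb P^{r'}.$$
The numbers $m,r,r'$ depend only on $g$.

**Proposition 1.** Let $X$ be a smooth irreducible curve over $\overline{\mathbb Q}$ with a morphism to $S$. Let $\ell,\ell'$ be linear forms in $x$ with algebraic integer coefficients, such that $t=\ell'/\ell$ is nonconstant on $X$. Assume that, for every embedding $\overline{\mathbb Q}\to\mathbb C_p$,
$$\max(|\ell|,|\ell'|)=\max_i|x_i|\quad\text{on }X(\mathbb C_p). \tag{4}$$
Then, for every root of unity $\zeta$ of sufficiently large prime order, the average of $h(B_P)-2h(A_P)$ over $P\in t^{-1}(\zeta)$ is at least $\frac12\log p$.

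**Proof.** *Step 1: a model.* Replacing $X$ by a finite cover leaves the averages unchanged for all but finitely many $\zeta$. By Gabber's lemma [De] and resolution of surfaces, we may assume that the compactification of $X$ has a regular projective model $\mathcal X/\mathcal O_K$ on which $A$ and $B$ extend to semiabelian schemes. Here $K$ is a number field containing $\mu_p$ over which all the data are defined. The isogeny $\phi$ also extends [FC, I.2.7].

Fix $v\mid p$ and work over $\mathcal O_{K_v}$. Put $\Pi=\operatorname{div}(p)$. Normalize intersection numbers so that $\Pi\cdot\mathcal L$ is the generic degree of $\mathcal L$. Let $d_0$ be the generic degree of $\omega_A$, and put $\eta=2g/(p-1)\le\frac14$.

For a vertical divisor $V$ and $P\in X(\overline{K_v})$, let $V(P)$ be the valuation at $P$ of a local equation of $V$, where $p$ has valuation $1$. If $P$ specializes to a point lying on only one component $\Gamma$ of the special fibre, then
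$$V(P)=\operatorname{mult}_\Gamma V/\operatorname{mult}_\Gamma\Pi.$$
Every closed point of the special fibre is the specialization of some $P$.

Let $J$ be the divisor of $\phi^*:\omega_B\to\omega_A^2$. It is vertical, because $[p]$ factors through $\phi$. Put $V=g\Pi-J$, so that
$$\mathcal O(V)\cong\omega_B\otimes\omega_A^{-2}.$$
We will prove
$$V\cdot\omega_A\ge(1-2\eta)d_0. \tag{5}$$

*Step 2: the Hodge–Tate map.* Let $M=\operatorname{Hom}(A[p],\mu_p)\cong\mathbb F_p^{2g}$, taken over the generic point. We check that every $\lambda\in M$ extends to the group scheme $A[p]$ over all of $\mathcal X$.

That scheme is flat, quasi-finite and a local complete intersection over $\mathcal X$. It is therefore Cohen–Macaulay, and it suffices to extend $\lambda$ in codimension one. Over a henselian discrete valuation ring, the points of its closed fibre lie in its finite part. There $\lambda$ extends, by properness of the Cartier dual.

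Pulling back $dT/T$ now gives
$$\alpha:M\otimes\mathcal O_{\mathcal X}/p\to\Omega_A/p.$$
Consider the ideal generated by $p$ and the $g\times g$ minors of local lifts of $\alpha$. After blowing up closed points, it equals $\mathcal O(-U)$ for an effective vertical divisor $U$.

At a point $P$, choose a lift $\tilde\alpha:\mathcal O^{2g}\to\Omega_{A,P}$, with image $\Omega'$ and kernel $W$. Every character of the finite part of $A_P[p]$ extends to $A_P[p]$. So (F4) and Nakayama's lemma give $\Omega'\supset p^{1/(p-1)}\Omega_{A,P}$. Hence $\Omega_{A,P}/\Omega'$ has length $U(P)\le\eta/2$, where lengths are normalized so that $\mathcal O/p$ has length $1$. Thus
$$0\le U\le\tfrac\eta2\Pi. \tag{6}$$

Put $\mathcal M=\omega_A(-U)$. By (6), the divisor $\Pi-U$ contains every component $\Gamma$. The minors therefore define global sections of $\mathcal M|_\Gamma$, independent of the lifts, and these sections generate $\mathcal M|_\Gamma$. In particular $\Gamma\cdot\mathcal M\ge0$.

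These sections are the Plücker coordinates of a morphism from $\Gamma$ to the Grassmannian of $M\otimes\overline{\mathbb F}_p$. It sends the specialization of $P$ to the reduction $\overline W$ of $W$. If $\Gamma\cdot\mathcal M>0$, this morphism is nonconstant. The transpose $u^t$ has only finitely many invariant subspaces, because its eigenvalues are distinct. So $\overline W$ is not $u^t$-invariant at a general point of such a component.

*Step 3: a local estimate.* The cokernel of $\phi^*:\Omega_{B,P}\to\Omega_{A,P}^2$ has length $J(P)$. It is the module of invariant differentials of the flat group scheme $\ker\phi_P$.

This group is killed by $p$. The characters $(-u^t\lambda,\lambda)$ are trivial on its generic fibre, hence on the whole group. Let $\tilde u$ be an integral lift of $u^t$. Then $\phi^*\Omega_{B,P}$ contains
$$N=(p\Omega'\times0)+\{(-\tilde\alpha\tilde u\lambda,\tilde\alpha\lambda):\lambda\in\mathcal O^{2g}\}.$$
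The second projection $N\to\Omega'$ is onto, so
$$(\Omega')^2/N\cong\Omega'/(p\Omega'+\tilde\alpha\tilde uW).$$
If $\overline W$ is not invariant, then $\tilde\alpha\tilde uW$ contains a primitive vector of $\Omega'$. The quotient then has length at most $g-1$. In that case
$$J(P)\le2U(P)+g-1,\qquad\text{so}\qquad V(P)\ge1-\eta.$$

*Step 4: intersection numbers.* Steps 2 and 3 give
$$V\cdot\mathcal M\ge(1-\eta)\,\Pi\cdot\mathcal M=(1-\eta)d_0.$$
By (F2), both $\omega_A$ and $\omega_B$ have nonnegative degree on every component. With (6), this gives
$$V\cdot U=U\cdot\omega_B-2\,U\cdot\omega_A\ge-\eta d_0.$$
Adding the two inequalities proves (5).

*Step 5: the fibres of $t$.* By (4) and (F1), the sections $\ell,\ell'$ generate $\omega_A^m$. So $t$ extends to a morphism from the model to $\mathbb P^1$, of generic degree $md_0$. The contracted components map to finitely many points.

If $\zeta$ has large prime order, none of its conjugates reduces to one of these points. The pullback of the closure of $\zeta$ then has no vertical component, and
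$$\sum_{t(P)=\zeta}V(P)=m\,(V\cdot\omega_A).$$
By (5), the average of $V(P)$ over the fibre is at least $\frac12$. This holds for every $v\mid p$ and every conjugate of $\zeta$.

By (F3), $h(B_P)-2h(A_P)$ equals $\log p$ times the average of $V(P)$ over the $p$-adic embeddings of a field of definition of $P$. The proposition follows. ∎

### 3.3 There are few small points

**Proposition 2.** There are $c,\kappa,p_0>0$, depending only on $g$, with the following property. For $p\ge p_0$, there are at most $p^\kappa$ pairs $(x(P),y(P))$ with $P\in S(\overline{\mathbb Q})$ and
$$h_W(x(P))+h_W(y(P))\le c\log p.$$

**Proof.** Let $H\ge1$, and let $\Sigma$ be a finite set of pairs $(x(P),y(P))$ whose sum of heights is at most $H$. We show that, for suitable $\kappa$, the inequality $\#\Sigma>p^\kappa$ implies $\log p\le CH$. This suffices.

*Step 1: degrees.* Let $T^\circ$ be the image of $S$ in $\mathbb P^r\times\mathbb P^{r'}$, and let $T$ be its closure. Since $S\to\mathcal A_g$ is finite, $T^\circ$ is the open part of $T$ lying over $\mathcal A_g$. Let $\mathcal L_1,\mathcal L_2$ be the two hyperplane bundles. Degrees of subvarieties refer to the Segre embedding.

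The family $(B\times B^t)^4$ is isogenous to $A^{16}$. In characteristic zero, an isogeny identifies the Hodge bundles of semiabelian extensions. Hence $\deg\mathcal L_2=16\deg\mathcal L_1$ on every irreducible curve in $T$ that meets $T^\circ$.

Let $Y\subset T$ be irreducible of dimension $d\ge1$ and meet $T^\circ$. Cutting $Y$ by $d-1$ general sections of the $\mathcal L_i$ gives a curve with no component in the boundary. Consequently
$$\deg Y=17^d\,(\mathcal L_1^d\cdot Y). \tag{7}$$
In particular $\deg T\le Cp^{4g^2}$.

*Step 2: a subvariety in which $\Sigma$ is dense enough.* Start with $Y=T$. Suppose some form of degree at most $2\deg Y$ vanishes on $\Sigma\cap Y$ but not on $Y$. Cut $Y$ by this form, and replace $Y$ by a component containing the most points of $\Sigma$.

The new degree is at most $2(\deg Y)^2$, and the number of points drops by at most that factor. If this process reaches dimension zero, then $\#\Sigma\le p^\kappa$ for some $\kappa=\kappa(g)$.

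So if $\#\Sigma>p^\kappa$, we obtain an irreducible $Y$ meeting $T^\circ$, of dimension $d\ge1$ and degree $\delta$, with this property:

> (∗) Every form of degree at most $2\delta$ that vanishes on $\Sigma\cap Y$ vanishes on $Y$.

*Step 3: a projection.* The image of $Y$ in $\mathbb P^r$ has dimension $d$. Take the closure in $\mathbb P^r_{\mathbb Z}$ of the union of its Galois conjugates. The fibre at $p$ has dimension $d$. There is thus a nonzero polynomial over $\mathbb F_p$, in the coefficients of $d+1$ linear forms, that vanishes whenever these forms have a common zero on that fibre.

Substitute for the coefficients powers of a single variable, chosen so that the polynomial stays nonzero. Then specialize that variable to a root of unity of large prime order. We obtain linear forms $\ell_0,\dots,\ell_d$ whose coefficients are roots of unity, and
$$\max_i|\ell_i|=\max_j|x_j|\quad\text{on }Y(\mathbb C_p) \tag{8}$$
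for every $p$-adic embedding. By (7), the morphism $\pi=(\ell_0:\dots:\ell_d):Y\to\mathbb P^d$ has degree $17^{-d}\delta$.

*Step 4: equations of small height.* Renumber so that $y_0\not\equiv0$ on $Y$, and fix $j$. The linear projection
$$\rho=(\ell_0y_0:\dots:\ell_dy_0:\ell_0y_j)$$
maps $Y$ with some degree $e$ onto a hypersurface $f=0$ of some degree $k$. By Bézout's theorem, $ek\le\delta$.

Let $\mathcal P_k$ be the space of forms of degree $k$ in $d+2$ variables. By (∗), the forms of degree $2k$ vanishing at all defined points of $\rho(\Sigma\cap Y)$ are exactly the elements of $f\mathcal P_k$. We estimate the height of this subspace in two ways; see [BG, §§1.6, 2.8] for the standard facts used.

The subspace is cut out by at most $\dim\mathcal P_{2k}\le2^{d+1}\dim\mathcal P_k$ independent linear equations, each of height at most $2k(H+C)$. By duality and Hadamard's inequality, its height is at most $CkH\dim\mathcal P_k$.

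Now take the exterior product of the multiples of $f$ by all monomials of degree $k$. At a finite place its norm is $|f|^{\dim\mathcal P_k}$, by Gauss's lemma. At an infinite place its norm is at least $(\exp(-Ck)\|f\|)^{\dim\mathcal P_k}$, because Gelfond's inequality bounds every singular value of multiplication by $f$ from below. So the height of the subspace is at least $(h_W(f)-Ck)\dim\mathcal P_k$.

Comparing the two estimates gives
$$h_W(f)\le CkH. \tag{9}$$

*Step 5: conclusion.* Choose an irreducible closed $Y'\subset S$ mapping onto $Y\cap T^\circ$. There is a dense open $O\subset\mathbb A^d\subset\mathbb P^d$ with the following properties.

- Over $O$, the maps $Y'\to Y\to\mathbb P^d$ are finite étale and surjective, and $y_0\ne0$.
- For each $j$ and each $z\in O$, the corresponding polynomial $f(1,z,\xi)^e$ is a nonzero constant multiple of $\prod_{Q\in\pi^{-1}(z)}\big(\xi-(y_j/y_0)(Q)\big)$.

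Let $z\in O$ have roots of unity as coordinates. By (9), the polynomial $f(1,z,\xi)$ has height at most $CkH$. Hence
$$\sum_{Q\in\pi^{-1}(z)}h_W\big((y_j/y_0)(Q)\big)\le CekH\le C\delta H.$$
Sum over $j$ and divide by the number $17^{-d}\delta$ of points. The average of $h_W(y)$ over the fibre is then at most $CH$. By (F1) and (F3), the average of $h(B_P)-2h(A_P)$ over the fibre in $Y'$ is also at most $CH$.

Choose roots of unity $z_1,\dots,z_{d-1}$ such that the line with these first coordinates meets $O$. The preimage in $Y'$ of its intersection with $O$ is a disjoint union of smooth curves. By (8), each curve satisfies (4) with $\ell=\ell_0$ and $\ell'=\ell_d$.

Take $z_d$ to be a root of unity of large prime order. Proposition 1 shows that the same average is at least $\frac12\log p$. Hence $\log p\le CH$. ∎

### 3.4 Application to CM points

Let $A$ be a CM abelian variety, and let $R$ be the centre of $\operatorname{End}(A)$. The variety $(A\times A^t)^4$ is principally polarizable and has height $8h(A)$. The centre of its endomorphism ring is a suborder of $R$, so its discriminant is at least $D_A$. We may therefore assume that $A$ is principally polarized. Since $h\ge-C$, we may also assume that $D=D_A$ is large.

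Put $\theta=b/(\kappa+2)$. The product of the primes in $[D^\theta,2D^\theta]$ exceeds $D$, so one of them, $p$, does not divide $D$.

Since $A$ has CM, $\operatorname{End}(A)=\operatorname{End}_R(H_1(A,\mathbb Z))$. The ring $R\otimes\mathbb Z_p$ is a product of unramified discrete valuation rings. Hence $\operatorname{End}(A)$ surjects onto $\operatorname{End}_{R/p}(A[p])$.

The latter ring contains an étale $\mathbb F_p$-algebra of dimension $2g$ over which $A[p]$ is free of rank one. On this algebra, the discriminant of the characteristic polynomial is a nonzero polynomial of degree less than $p$. So some $u\in\operatorname{End}(A)$ has distinct eigenvalues on $A[p]$.

Choose a symplectic basis of $A[p]$, and use the matrix of $u$ in §3.2. We obtain a point $P\in S$. The map $(a,a')\mapsto(pa,a'-ua)$ shows that $B_P\cong A\times A$. The same argument applies to every conjugate of $P$ over $\mathbb Q(\mu_p)$. By (F1), all these conjugates satisfy
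$$h_W(x)+h_W(y)\le C(h(A)+C).$$

By (F5), they give $\gg D^b/p$ distinct values of $x$. For large $D$ this exceeds $p^\kappa$. Proposition 2 now gives
$$C(h(A)+C)>c\log p\ge c\theta\log D.$$
This is the lower bound.

Finally, there are finitely many orders $R$ of bounded rank and discriminant. Each has finitely many lattices of rank $2g$, by the Jordan–Zassenhaus theorem, and finitely many CM types. These data determine $A$. This proves the finiteness assertion. ∎

## 4. Theorem C and the upper bound

Arithmetic degrees are divided by the degree of the field of definition.

**Lemma 3.** Let $X/\overline{\mathbb Q}$ be a principally polarized abelian variety of dimension $n$. Give $\Omega_X$ its Néron lattice and Hodge metric. For every $\epsilon>0$, every quotient bundle $Q$ of $\Omega_X$ satisfies
$$\widehat{\deg}\,Q\ge-\epsilon h(X)-C_{n,\epsilon}.$$

**Proof.** Take a smooth projective toroidal compactification of the moduli space with level $3$ structure. It carries an ample bundle $\mathcal H=\omega^a(-\partial)$, where $\partial$ is effective and its support is the whole boundary [FC, V.5].

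In characteristic zero, $\Omega$ is nef on this compactification, by the semipositivity theorem [Ka]. So is $\mathcal F=\bigwedge^{\operatorname{rk}Q}\Omega$. Hence, for every $N\ge1$, the bundle $\mathcal O(N)\otimes\mathcal H$ is ample on the projective bundle of line quotients of $\mathcal F$. Choose finitely many sections generating a power of it.

View them as sections of the same power of $\mathcal O(N)\otimes\omega^a$. They vanish on the boundary, and the Hodge metric grows only logarithmically there. So their archimedean norms are bounded. After multiplication by a fixed integer they are integral for the Néron lattices, because the semiabelian family extends to a proper model over $\mathbb Z$ [FC, IV.5].

Evaluate one of these sections that does not vanish at $(X,\det Q)$. This gives
$$N\,\widehat{\deg}\,Q+a\,h(X)\ge-C_{n,N}.$$
Take $N\ge a/\epsilon$ and use that $h$ is bounded below. ∎

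**Proof of Theorem C.** Let $A$ have type $(\mathcal O_E,\Phi)$. Yuan and Zhang define $h(\Phi,\tau)$ as half the arithmetic degree of
$$\mathcal N=\Omega(A)_\tau\otimes\Omega(A^t)_{\bar\tau}.$$
The factors are the quotient eigenlines, and the metric comes from the canonical pairing. By [Zh, Theorem 1.7] and [YZ, Theorem 2.3], respectively,
$$h(\Phi,\tau)=a_E+\sum_{\sigma\in\Phi\setminus\{\tau\}}w(\tau,\sigma)+O(1),\qquad h(\Phi)\le\sum_{\tau\in\Phi}h(\Phi,\tau). \tag{10}$$

Apply Zarhin's trick to an $E$-compatible polarization of $A$. This gives an $E$-compatible principal polarization on $X=(A\times A^t)^4$. Let
$$Q=(\Omega(A)_\tau\oplus\Omega(A^t)_{\bar\tau})^4.$$
The polarization identifies $Q$ with the corresponding quotient for $X^t$, and identifies the canonical pairing with the Hodge metric. The eigenspaces are orthogonal. Hence $(\det Q)^2\cong\mathcal N^8$, isometrically up to a normalizing constant. Since $h(X)=8h(\Phi)$, Lemma 3 gives
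$$h(\Phi,\tau)\ge-\epsilon h(\Phi)-C. \tag{11}$$

We have $w(\tau,\bar\sigma)=-w(\tau,\sigma)$ and $w(\gamma\tau,\gamma\sigma)=w(\tau,\sigma)$ for $\gamma\in G$. So
$$s=\sum_{\sigma\in\Phi\setminus\{\tau\}}|w(\tau,\sigma)|$$
depends only on $E$. By (10), every CM type satisfies $h(\Phi)\le g(a_E+s)+C$.

Choose $\Phi\ni\tau$ such that $w(\tau,\sigma)\le0$ for every other $\sigma\in\Phi$. Then (10) and (11) give
$$a_E-s\ge-\epsilon g(a_E+s)-C.$$
Rearranging and renaming $\epsilon$ proves both assertions. ∎

**Proof of the upper bound in Theorem B.** Put $\lambda=(L'/L)(1,\chi_{E/F})$. By (2) and the functional equation,
$$\bar h(E)=\lambda/2+O(\log d_E).$$

Choose a cyclic cubic field not contained in $E$, with conductor bounded in terms of $g$. Let $E'$ be its compositum with $E$, and let $\psi$ be a corresponding cubic character over $F$. The $L$-function attached to $E'$ in (2) is
$$L(s,\chi_{E/F})\,L(s,\chi_{E/F}\psi)\,L(s,\chi_{E/F}\bar\psi).$$
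The last two characters are not real. By the classical zero-free region, their logarithmic derivatives at $1$ are $O(\log d_E)$. Therefore
$$3g\,a_{E'}=\lambda/2+O(\log d_E).$$

The CM type of $E'$ induced by $\Phi$ has height $3h(\Phi)$. Apply Theorem C to it with $\epsilon=\frac12$, and average over $\Phi$. This gives
$$3\lambda\le\tfrac52\lambda+O(\log d_E).$$
Thus $\lambda\le C\log d_E$. Theorem C for $E$ now gives $h(\Phi)\le C\log d_E$.

For a general CM abelian variety $A$, replace its period lattice by the lattice it generates over the maximal order of $R\otimes\mathbb Q$. This is an isogeny of degree at most $D_A^{\,g}$. Its target is a product of varieties with CM by maximal orders of discriminant at most $D_A$. By (F3), $h(A)\le C\log D_A$. ∎

## 5. Proof of Corollary D

The functional equation gives
$$h^{\rm Col}(\Phi)=\tfrac12\mu(b_\Phi)+\sum_\chi m_\chi\,(L'/L)(1,\chi)+O_g(1).$$

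By Artin induction, every odd character is a rational combination of characters induced from odd linear characters of the subgroups $\langle x,\iota\rangle$. The corresponding Hecke $L$-functions are entire factors of $\zeta_{\tilde E}$, so they have no zeros in the given half-plane. Littlewood's standard estimate then bounds their logarithmic derivatives at $1$ by $O_{g,\eta}(\log\log d_E)$.

By (3), $m_\chi\ge0$. The nonzero $m_\chi$ belong to a finite set depending only on $g$. An element in the kernel of every $\chi$ with $m_\chi>0$ fixes every conjugate of $\Phi$. It is therefore trivial, because $\Phi$ is primitive.

So every prime ramified in $E$ divides the conductor of some $\chi$ with $m_\chi>0$. This gives $\mu(b_\Phi)\asymp_g\log d_E$. Hence $h^{\rm Col}(\Phi)\asymp_g\log d_E$ for large $d_E$. Theorem B gives the same estimate for $h(\Phi)$, since $D_A=d_E$ for primitive $\Phi$. ∎
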